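\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjectureo}[theorem]{Optimistic Conjecture}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\M}{\mathbf{M}}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Weyl constants for the volume spectrum of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The universal constant in the Weyl law for the volume spectrum is known only for curves in surfaces. We determine it for hypersurfaces in $n$-manifolds up to a factor that tends to $\sqrt{\pi/2}$; it grows like $\sqrt n$. The lower bound comes from a sharp inequality between the volume spectrum and the Laplace spectrum under non-negative Ricci curvature. We also prove that sweepouts by nodal sets, which are optimal on the round $2$-sphere, fail to be asymptotically optimal on every closed manifold of dimension at least three.
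\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold and let $\mathcal Z_k(M;\Z_2)$ be its space of mod $2$ flat $k$-cycles. By the work of Almgren this space has a distinguished cohomology class $\alpha$ of degree $n-k$, which detects families that sweep out $M$. A continuous family $F$ with $F^*\alpha^p\neq0$ is called a $p$-sweepout. The $p$-width is
$$\omega_p^k(M)=\inf_F\ \sup_x\ \M(F(x)),$$
where $F$ runs over $p$-sweepouts with no concentration of mass \cite{LMN}.

Gromov \cite{Gr88,Gr03} proposed to treat these numbers as a non-linear spectrum, and predicted the Weyl law
\begin{equation}\label{weyl}
\lim_{p\to\infty}\omega_p^k(M)\,p^{-\frac{n-k}{n}}=a(n,k)\Vol(M)^{\frac kn}.
\end{equation}
Gromov and Guth \cite{Gu} found the order of growth in $p$. The law was proved by Liokumovich, Marques and Neves \cite{LMN} for $k=n-1$, by Guth and Liokumovich \cite{GL} for $(n,k)=(3,1)$, by Staffa \cite{St} for $k=1$, and recently by Wu \cite{Wu} in the remaining cases.

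These proofs show that the limit exists without computing it. The problem of finding $a(n,k)$ is raised in \cite{LMN} and again in \cite{GL}. The only known value is $a(2,1)=\sqrt\pi$, due to Chodosh and Mantoulidis \cite{CM}, whose proof relies on the integrability of the sine-Gordon equation in the plane.

This paper is about hypersurfaces. We write $\omega_p=\omega_p^{n-1}$ and $a_n=a(n,n-1)$, and we let $v_n$ be the volume of the unit ball in $\R^n$. Tiling by cubes gives $a_n\geq1$, and zero sets of polynomials give $a_n\le(1+o(1))\,n/\sqrt e$. We know of no earlier estimate that improves the order of either bound. Our main result is that the truth lies halfway between them.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for all $n\geq2$
$$2\ \le\ a_n\,v_n^{1/n}\ \le\ \sqrt{2\pi}+C\,\frac{\log n}{n}.$$
In particular, $0.48\sqrt n\le a_n\le0.61\sqrt n$ for all large $n$.
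\end{theorem}

Let $0=\lambda_0<\lambda_1\le\cdots$ be the Laplace eigenvalues of $M$. In view of the classical Weyl law
\begin{equation}\label{classical}
\sqrt{\lambda_p}\sim2\pi\Big(\frac{p}{v_n\Vol(M)}\Big)^{1/n},
\end{equation}
Theorem \ref{main} says that on every closed manifold
$$\frac1\pi\ \le\ \lim_{p\to\infty}\frac{\omega_p(M)}{\sqrt{\lambda_p}\,\Vol(M)}\ \le\ \frac1{\sqrt{2\pi}}+C\,\frac{\log n}{n}.$$
So the linear and the non-linear spectrum are asymptotically proportional, with a factor that stays bounded above and below as the dimension grows.

\subsection{Polynomials and nodal sets}
The polynomials of degree at most $d$ restrict to a space of functions on $S^n$ of dimension $\sim2d^n/n!$. By the Crofton formula their zero sets have area at most $d\,|S^{n-1}|$. Hence
\begin{equation}\label{beta}
a_n\le\beta_n:=\Big(\frac{n!}{2}\Big)^{1/n}\frac{|S^{n-1}|}{|S^n|^{\frac{n-1}{n}}}=\frac{2}{c_n\,v_n^{1/n}},
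\end{equation}
where $c_n$ is the mean of $|\theta_1|$ over $\theta\in S^{n-1}$. These sweepouts are among the candidates for asymptotic optimality suggested in \cite{LMN}, and \cite{CM} shows that $a_2=\beta_2$. Chu and Li \cite{CL} proved that quadrics do not give the $13$th width of $S^3$, but this says nothing about the limit. We show that dimension two is the only one in which the candidate is correct.

\begin{theorem}\label{strict}
For every $n\geq3$ we have $a_n<\beta_n$. In dimension three,
$$1.24<a_3<2.44,\qquad\text{while}\qquad\beta_3=2.481\ldots$$
\end{theorem}

On a general manifold the natural analogue of the polynomial family is formed by the nodal sets of linear combinations of the eigenfunctions $\phi_0,\dots,\phi_p$. Put
$$\overline\omega_p(M)=\sup\big\{\M(\partial\{f>0\}):\ f\in\operatorname{span}(\phi_0,\dots,\phi_p)\big\}.$$
Marques and Neves \cite[Section 9]{MN} suggested comparing $\overline\omega_p$ with $\omega_p$, and asked whether this family is asymptotically optimal; see also \cite{BBH,Ta}. For $n\geq3$ the ratio never tends to one.

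\begin{corollary}\label{nodal}
For every closed Riemannian manifold of dimension $n\geq3$,
$$\liminf_{p\to\infty}\frac{\overline\omega_p(M)}{\omega_p(M)}\ \geq\ \frac{\beta_n}{a_n}\ >\ 1.$$
Moreover, $\beta_n/a_n\geq(1-o(1))\sqrt n$ as $n\to\infty$.
\end{corollary}

\subsection{Parametric Buser inequality}
Buser's inequality \cite{Bu} says that, under non-negative Ricci curvature, a hypersurface that bisects $M$ has area at least $c\sqrt{\lambda_1}\Vol(M)$. Ledoux \cite{Le} used the heat semigroup to prove it with $c$ independent of the dimension. We need a version for families.

The usual way to bound $\omega_p$ from below is to find a member of the family that bisects $p$ disjoint regions. In high dimensions this is wasteful. Neighbouring sheets of a typical nodal set with frequency $\sqrt{\lambda_p}$ are at distance about $1/\sqrt{\lambda_p}$, whereas a cube of volume $\Vol(M)/p$ has a side about $\sqrt n$ times longer. It is better to spend the $p$ parameters on orthogonality to the first $p$ eigenfunctions. This leads to the following inequality, which holds for every $p$.

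\begin{theorem}\label{buser}
Let $M$ be a closed connected manifold of dimension $n\geq2$ with non-negative Ricci curvature. Then for all $p\geq1$
$$\omega_p(M)\ \geq\ \frac1\pi\sqrt{\lambda_p}\,\Vol(M).$$
For every $n$ and $p$, equality is attained by a flat torus.
\end{theorem}

To obtain the sharp constant we pass from hypersurfaces to phase transitions, using the work of Gaspar and Guaraco \cite{GG} and Dey \cite{Dey}, and then let the interface grow thicker. Modica's gradient estimate \cite{Mo,FV} shows that the min-max energy cannot increase in the process. Once the interface is as thick as a wavelength, the min-max energy can be read off from the Laplace spectrum.

\subsection{Parametric Rice inequality}
Consider trigonometric polynomials with frequencies of length at most $1$ on a large flat torus. By Rice's formula, the zero set of a random one has expected area at most $1/\sqrt{2\pi}$ per unit volume. The worst one, which is a product of sines, has about $\sqrt n$ times more. A sweepout is measured by its worst member, so the whole space of polynomials is a poor choice.

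On the other hand, dividing the number of parameters by a power of $n$ changes $p^{1/n}$ only by a factor $1+O(\frac{\log n}{n})$. We show that a random subspace, whose dimension is smaller by such a power, has no member much worse than the average (Theorem \ref{rice}). The scheme is that of Milman's proof of Dvoretzky's theorem \cite{Mi}. The difficulty is that the area of a zero set is not a continuous function of the polynomial.

This argument needs $n$ to be large. Theorem \ref{strict} comes from a different observation. The area of a hypersurface can be estimated by intersecting it with lines in finitely many directions, and B\'ezout's bound on those lines restricts the frequencies only in those directions. We may therefore enlarge the ball of frequencies to a circumscribed polytope. For $n\geq3$ the gain in parameters exceeds the loss from using finitely many directions.

\subsection{What remains open}
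We do not find the exact value of any new constant. The bounds in Theorem \ref{main} differ asymptotically by the factor $\sqrt{\pi/2}=1.253\ldots$, and we prove nothing for $k<n-1$. Equality in Theorem \ref{buser} is attained by parallel hyperplanes, which form a family with very few parameters. This suggests that the lower bound is the one to improve.

\begin{conjectureo}
$\lim_{n\to\infty}a_n/\sqrt n=1/\sqrt e$.
\end{conjectureo}

\subsection{Organization}
Section \ref{sec:zero} collects elementary facts about zero sets on flat tori. Section \ref{sec:buser} contains the proof of Theorem \ref{buser}, and Section \ref{sec:rice} the proof of the parametric Rice inequality. In Section \ref{sec:polytopes} we construct sweepouts from polytopes. The remaining statements of the introduction are deduced in Section \ref{sec:proofs}.

\section{Sweepouts by zero sets}\label{sec:zero}

\subsection{Trigonometric polynomials}
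Let $\T_L=\R^n/L\Z^n$. For an origin-symmetric convex body $K\subset\R^n$, let $V(K,L)$ be the space of real functions of the form $\sum b_\xi e^{i\xi\cdot x}$ with $\xi\in K\cap\frac{2\pi}{L}\Z^n$. Then
\begin{equation}\label{dim}
\dim V(K,L)\sim|K|\,(L/2\pi)^n\qquad\text{as }L\to\infty.
\end{equation}
For $f\neq0$ let $Z_f=f^{-1}(0)$. This is an $(n-1)$-rectifiable set, and $\Area$ denotes $(n-1)$-dimensional Hausdorff measure. The next lemma is standard \cite{Gu,BBH}.

\begin{lemma}\label{linear}
Let $V\subset V(K,L)$ be a subspace of dimension $p+1$. Then
$$\omega_p(\T_L)\le\sup_{f\in V\setminus\{0\}}\Area(Z_f).$$
\end{lemma}

\begin{proof}
Since $Z_f$ has measure zero, the set $\{f>0\}$ depends continuously on $f\neq0$ in $L^1$. So $[f]\mapsto\partial\{f>0\}$ is a flat continuous family over $\R P^p$. The non-trivial loop in $\R P^p$ lifts to a path from a set to its complement. Hence $\alpha$ pulls back to the generator of $H^1(\R P^p;\Z_2)$, and the family is a $p$-sweepout.

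Almost every coordinate circle meets $Z_f$ in a number of points bounded in terms of $K$ and $L$. The area of $Z_f$ in a ball of radius $r$ is therefore $O(r^{n-1})$, uniformly in $f$. Thus there is no concentration of mass.
\end{proof}

\subsection{Crofton systems}
A \emph{Crofton system} is a finite collection of unit vectors $\theta_i$ and numbers $m_i>0$ such that
\begin{equation}\label{system}
\sum_i m_i\,|\theta_i\cdot\nu|\geq|\nu|\qquad\text{for all }\nu\in\R^n.
\end{equation}
Its \emph{weight} is $m=\sum m_i$. It is \emph{rational} if each $\theta_i$ is a multiple of an integer vector. Any system can be made rational by moving the $\theta_i$ slightly and multiplying the $m_i$ by a factor close to $1$. Riemann sums for the uniform measure on the sphere then give rational systems with weight arbitrarily close to $1/c_n$.

For a standard Gaussian vector $\gamma$ in $\R^n$ we have $\sqrt{2/\pi}=\E|\gamma_1|=c_n\E|\gamma|$. It follows that
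\begin{equation}\label{cn}
1/c_n\le\sqrt{\pi n/2},\qquad 1/c_n\sim\sqrt{\pi n/2}.
\end{equation}

Let $\theta$ be a rational direction. The geodesics of $\T_L$ in this direction are closed and have a common length $\ell\geq L$. If $f\ne0$, then $t\mapsto f(x+t\theta)$ is not identically zero for almost every $x$. Let $d_\theta(f)$ be its number of zeros in a period, divided by $\ell$ and averaged over $x\in\T_L$.

\begin{lemma}\label{crofton}
For every rational Crofton system and every non-zero $f\in V(K,L)$,
$$\Area(Z_f)\le L^n\sum_i m_i\,d_{\theta_i}(f),\qquad d_{\theta_i}(f)\le\frac1\pi\max_{\xi\in K}|\xi\cdot\theta_i|.$$
\end{lemma}

\begin{proof}
Let $\nu$ be a unit normal to $Z_f$. The area formula for the projection along $\theta$ gives $\int_{Z_f}|\theta\cdot\nu|=L^nd_\theta(f)$. The first inequality now follows from (\ref{system}). A non-zero trigonometric polynomial with period $\ell$ and frequencies in $[-\kappa,\kappa]$ has at most $\kappa\ell/\pi$ zeros in a period. This gives the second inequality.
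\end{proof}

\section{Parametric Buser inequality}\label{sec:buser}

In this section $M$ is closed and connected, with non-negative Ricci curvature. Until the last subsection we assume that $n\geq3$.

\subsection{Phase transitions}
Fix $\delta\in(0,1)$. Choose an even Schwartz function $\chi\le1$ that equals $1$ on $[-1+\delta,1-\delta]$, is positive on $(-1,1)$, is negative outside $[-1,1]$, and has $\chi'(1)<0$. Put
$$W(t)=\int_t^1s\,\chi(s)\,ds.$$
The function $W$ is even and non-negative, and it is bounded together with its derivatives. Its only critical points are a local maximum at $0$ and non-degenerate minima at $\pm1$, where it vanishes. Since $\chi\le1$, we have
\begin{equation}\label{W}
W(t)\geq W(0)-\frac{t^2}{2},\qquad W(0)\geq\frac{(1-\delta)^2}{2},\qquad \sigma:=\int_{-1}^1\sqrt{2W}\le\frac\pi2.
\end{equation}

For $u\in H^1(M)$ and $\eps>0$ let
$$E_\eps(u)=\int_M\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}.$$
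Let $\mathcal A_p$ be the class of non-empty compact sets $A=-A\subset H^1(M)$ that admit no odd continuous map to $S^{p-1}$. This class is preserved by odd continuous maps $H^1(M)\to H^1(M)$. Define
$$\gamma(\eps)=\inf_{A\in\mathcal A_p}\max_AE_\eps.$$

We use two known results. The first is Dey's upper bound \cite{Dey} for the Allen--Cahn widths of \cite{GG}. It is proved for sets of $\Z_2$-cohomological index at least $p+1$, all of which belong to $\mathcal A_p$. It needs no curvature assumption.

\begin{theorem}[Dey]\label{dey}
$\limsup_{\eps\to0}\gamma(\eps)\le\sigma\,\omega_p(M)$.
\end{theorem}

The second is Modica's estimate \cite{Mo}, in the form proved by Farina and Valdinoci \cite{FV} for closed manifolds with non-negative Ricci curvature.

\begin{theorem}[Modica, Farina--Valdinoci]\label{modica}
Every smooth solution of $\eps^2\Delta u=W'(u)$ on $M$ satisfies $\frac{\eps^2}{2}|\nabla u|^2\le W(u)$.
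\end{theorem}

\subsection{Thickening the interface}
We differentiate the min-max value with respect to $\eps$, in the spirit of Struwe's monotonicity trick \cite{Str}.

\begin{lemma}\label{monotone}
The function $\gamma$ is non-increasing.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{compare}
E_{\eps'}\le\max\{\eps/\eps',\eps'/\eps\}\,E_\eps,
\end{equation}
so $\gamma$ is locally Lipschitz. It is enough to show that its upper right Dini derivative $D$ at any $\eps$ is at most $0$. Choose $s_j\downarrow0$ with $(\gamma(\eps+s_j)-\gamma(\eps))/s_j\to D$.

The gradient of $E_\eps$ in $H^1(M)$ is
$$G(u)=\eps u+(1-\Delta)^{-1}\big(\eps^{-1}W'(u)-\eps u\big).$$
It is odd and globally Lipschitz. So for a small fixed $\tau>0$ the odd continuous map $Tu=u-\tau G(u)$ satisfies
\begin{equation}\label{step}
E_\eps(Tu)\le E_\eps(u)-\tfrac\tau2\|G(u)\|^2.
\end{equation}

Choose $A_j\in\mathcal A_p$ with $\max_{A_j}E_\eps\le\gamma(\eps)+s_j^2$. Truncation at $\pm1$ is odd and continuous and does not increase $E_\eps$, so we may assume that $|u|\le1$ for all $u\in A_j$. Since $T(A_j)\in\mathcal A_p$, there is $u_j\in A_j$ with
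\begin{equation}\label{high}
E_{\eps+s_j}(Tu_j)\geq\gamma(\eps+s_j).
\end{equation}
By (\ref{compare}), $\liminf E_\eps(Tu_j)\geq\gamma(\eps)$. Then (\ref{step}) forces $G(u_j)\to0$.

The sequence $u_j$ is bounded in $H^1(M)$, and $G(u)-\eps u$ is a compact map. After passing to a subsequence, $u_j$ and $Tu_j$ therefore converge in $H^1(M)$ to a function $u$ with $G(u)=0$. By elliptic regularity $u$ is a smooth solution of $\eps^2\Delta u=W'(u)$. From (\ref{step}) and (\ref{high}) we get
$$\frac{\gamma(\eps+s_j)-\gamma(\eps)}{s_j}-s_j\le\frac{E_{\eps+s_j}(Tu_j)-E_\eps(Tu_j)}{s_j}=\int_M\frac{|\nabla Tu_j|^2}{2}-\frac{W(Tu_j)}{\eps(\eps+s_j)}.$$
Letting $j\to\infty$ and applying Theorem \ref{modica}, we obtain
$$D\le\int_M\frac{|\nabla u|^2}{2}-\frac{W(u)}{\eps^2}\le0.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{buser}}
Put $\eps=\lambda_p^{-1/2}$ and let $A\in\mathcal A_p$. Some $u\in A$ is $L^2$-orthogonal to $\phi_0,\dots,\phi_{p-1}$, since otherwise the normalized projection to their span would be an odd map $A\to S^{p-1}$. This function satisfies $\int|\nabla u|^2\geq\lambda_p\int u^2$. By (\ref{W}),
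$$E_\eps(u)\geq\Big(\frac{\eps\lambda_p}{2}-\frac1{2\eps}\Big)\int_Mu^2+\frac{W(0)}{\eps}\Vol(M)=W(0)\sqrt{\lambda_p}\,\Vol(M).$$
Theorem \ref{dey} and Lemma \ref{monotone} now give
$$\frac\pi2\,\omega_p(M)\geq\sigma\,\omega_p(M)\geq\gamma(\lambda_p^{-1/2})\geq\frac{(1-\delta)^2}{2}\sqrt{\lambda_p}\,\Vol(M).$$
Letting $\delta\to0$ proves the inequality for $n\geq3$.

For $n=2$, apply it to the product of $M$ with a circle of small length $r$. The first $p+1$ eigenvalues do not change, and the volume is multiplied by $r$. Multiplying a sweepout of $M$ by the circle shows that the $p$-width of the product is at most $r\,\omega_p(M)$.

Finally, let $M$ be the product of a circle of length $L$ and a flat $(n-1)$-torus of unit volume. Put $d=\lceil p/2\rceil$. For large $L$ we have $\sqrt{\lambda_p}=2\pi d/L$. Trigonometric polynomials of degree at most $d$ on the circle give a $2d$-sweepout of $M$ of area at most $2d$, as in Lemma \ref{linear}. Hence $\omega_p(M)\le2d=\frac1\pi\sqrt{\lambda_p}\Vol(M)$. \qed

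\section{Parametric Rice inequality}\label{sec:rice}

Let $B$ be the closed unit ball of $\R^n$, and write $V=V(B,L)$ and $N=\dim V$. In this section $C,C_0,C_1$ denote absolute constants.

\begin{theorem}\label{rice}
There is $n_0$ such that for each $n\geq n_0$ and all sufficiently large $L$ the following holds. The space $V$ has a subspace of dimension $\lfloor n^{-25}N\rfloor$ in which every non-zero $f$ satisfies
$$\Area(Z_f)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L^n.$$
\end{theorem}

\subsection{Proof strategy}
We construct a function $\Phi$ on $V$ that dominates $\Area(Z_f)/L^n$, has nearly the same Gaussian mean, and has a Lipschitz constant that is polynomial in $n$ and independent of $L$. Concentration of measure then gives the subspace.

By Lemma \ref{crofton} it suffices to count zeros along lines. We sample $f$ on a grid of small step $h$ and count sign changes. A zero can escape this count only next to a sample point where $f$ is of relative size $h^2$, and such points are rare. Many zeros may hide in a long run of them, but Jensen's formula at the preceding sample point limits their number. (The use of Jensen's formula to bound nodal sets goes back to \cite{DF}.)

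\subsection{Counting zeros on a line}
For a bounded function $g$ on $\R$ put
$$Ag(t)=\int_\R|g(t+s)|\,\frac{ds}{1+s^2}.$$

\begin{lemma}\label{count}
There are absolute constants $C_0,C_1$ with the following property. Let $g\neq0$ be a real trigonometric polynomial with period $\ell$ and frequencies in $[-1,1]$. Let $0<h\le\frac12$ be such that $\ell/h$ is an integer. Call $t$ \emph{bad} if $|g(t)|\le C_0h^2Ag(t)$. Then the number of zeros of $g$ in a period is at most
$$\frac1h\,\big|\{t\in[0,\ell):g(t)g(t+h)\le0\}\big|+\frac{C_1\log(1/h)}{h}\,\big|\{t\in[0,\ell):t\text{ is bad}\}\big|.$$
\end{lemma}

\begin{proof}
Fix an entire function $k$ whose Fourier transform is smooth, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Then $|k(z)|\le Ce^{2|z|}/(1+|z|^2)$ on the real axis and, more precisely, $|k(z)|\le Ce^{2|\operatorname{Im}z|}/(1+|z|^2)$ on $\mathbb C$. For real $t$ and complex $z$ we have $g(t+z)=\int g(t+s)k(z-s)\,ds$. Since $1+s^2\le2(1+|z|^2)(1+|z-s|^2)$, it follows that
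\begin{equation}\label{growth}
|g(t+z)|\le Ce^{3|z|}Ag(t).
\end{equation}
By Cauchy's estimate there is $C_0\geq1$ such that $|g''|\le C_0Ag(t)$ on $[t,t+1]$.

Suppose that $t$ is not bad. We make two observations.
\begin{enumerate}
\item If $[t,t+h]$ contained two zeros, counted with multiplicity, we would have $|g(t)|\le\frac{h^2}{2}C_0Ag(t)$. So it contains at most one, and if it contains one then $g(t)g(t+h)\le0$.
\item By Jensen's formula and (\ref{growth}), the number of zeros within distance $r$ of $t$ is at most
$$\log\frac{\max_{|z|=er}|g(t+z)|}{|g(t)|}\le C\big(r+\log(1/h)\big).$$
\end{enumerate}

Consider a grid $t_0+h\Z$ in $\R/\ell\Z$, and assign to each grid point $t$ the interval $[t,t+h]$. By (1), the zeros in the intervals of points that are not bad are at most as many as the grid points with $g(t)g(t+h)\le0$.

Take a maximal run of $q$ consecutive bad grid points, and suppose that it is not the whole grid. Its intervals lie within distance $(q+1)h$ of the preceding grid point, which is not bad. By (2) they contain at most $C_1q\log(1/h)$ zeros. If the whole grid is bad, then $q=\ell/h$, and the same bound holds because $g$ has at most $\ell/\pi$ zeros. Adding these estimates and averaging over $t_0\in[0,h)$ proves the lemma.
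\end{proof}

\subsection{A Lipschitz majorant for the area}
Give $V$ the $L^2$ norm $\|\cdot\|$ of the normalized measure on $\T_L$. For an orthonormal basis $e_1,\dots,e_N$ and independent standard Gaussians $\gamma_j$, put
$$\mathbf f=N^{-1/2}\sum_j\gamma_je_j.$$
By translation invariance $\sum e_j^2\equiv N$, so each $\mathbf f(x)$ is a standard Gaussian. The set of frequencies is invariant under permutations and sign changes of the coordinates. Hence for every unit vector $\theta$
\begin{equation}\label{speed}
\E\,(\partial_\theta\mathbf f(x))^2=\frac1N\sum_\xi(\xi\cdot\theta)^2=\frac1{nN}\sum_\xi|\xi|^2\le\frac1n.
\end{equation}

\begin{proposition}\label{majorant}
For $n\geq n_0$ and $L\geq1$ there is a function $\Phi:V\to\R$ such that
\begin{enumerate}
\item $\Area(Z_f)\le L^n\Phi(f)$ for every $f\neq0$;
\item $|\Phi(f)-\Phi(f')|\le n^{11}\|f-f'\|$;
\item $\E\,\Phi(\mathbf f)\le\frac1{\sqrt{2\pi}}+\frac Cn$.
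\end{enumerate}
\end{proposition}

\begin{proof}
Fix a rational direction $\theta$. Choose $h\in[n^{-3},2n^{-3}]$ so that the length $\ell$ of the closed geodesics in this direction is an integer multiple of $h$. For $f\in V$ and $x\in\T_L$ write
$$a=f(x),\qquad b=f(x+h\theta),\qquad A=\int_\R|f(x+s\theta)|\,\frac{ds}{1+s^2}.$$
Let $\rho(a,b)$ be the distance from $(a,b)$ to the set $\{ab\le0\}\subset\R^2$. Let $\eta(s)$ equal $1$ for $s\le0$, equal $0$ for $s\geq h^2$, and be linear in between. Define
$$\Phi_\theta(f)=\frac1{hL^n}\int_{\T_L}\Big[\eta\big(\rho(a,b)\big)+C_1\log(1/h)\,\eta\big(|a|-C_0h^2A\big)\Big]\,dx.$$

The two $\eta$ terms dominate the indicator functions of the two sets in Lemma \ref{count}. So $d_\theta(f)\le\Phi_\theta(f)$ for $f\neq0$. The function $\eta$ is $h^{-2}$-Lipschitz, and $a$, $b$, $A$, as elements of $L^1(\T_L)$, are $\pi$-Lipschitz functions of $f\in L^1(\T_L)$. Therefore
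\begin{equation}\label{lip}
|\Phi_\theta(f)-\Phi_\theta(f')|\le Ch^{-3}\log(1/h)\,\|f-f'\|\le Cn^{10}\|f-f'\|.
\end{equation}

Now take $f=\mathbf f$. The curve $t\mapsto\mathbf f(x+t\theta)$ lies in the unit sphere of the space of square integrable random variables, and by (\ref{speed}) its speed is at most $n^{-1/2}$. So the angle between $a$ and $b$ is at most $h/\sqrt n$. Two jointly Gaussian centered variables at angle $\varphi$ have opposite signs with probability $\varphi/\pi$. Hence
$$\E\,\eta(\rho(a,b))\le\Prob(ab\le0)+\Prob(|a|\le h^2)+\Prob(|b|\le h^2)\le\frac{h}{\pi\sqrt n}+2h^2.$$
By Minkowski's inequality $\E A^4\le3\pi^4$, and so
$$\E\,\eta(|a|-C_0h^2A)\le\Prob(A>h^{-2/5})+\Prob(|a|\le h^2+C_0h^{8/5})\le Ch^{8/5}.$$
Together these give
\begin{equation}\label{mean}
\E\,\Phi_\theta(\mathbf f)\le\frac1{\pi\sqrt n}+2h+Ch^{3/5}\log(1/h)\le\frac1{\pi\sqrt n}+Cn^{-3/2}.
\end{equation}

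By (\ref{cn}) there is a rational Crofton system of weight at most $(1+\frac1n)\sqrt{\pi n/2}$. Put $\Phi=\sum m_i\Phi_{\theta_i}$. Then (1) follows from Lemma \ref{crofton}, (2) follows from (\ref{lip}) when $n$ is large, and (3) follows from (\ref{mean}).
\end{proof}

\subsection{Proof of Theorem \ref{rice}}
Let $q=\lfloor n^{-25}N\rfloor$. Let $T:\R^q\to V$ be the random linear map that sends the standard basis to independent copies of $\mathbf f$. It is injective almost surely. In orthonormal bases it is a standard Gaussian $N\times q$ matrix divided by $\sqrt N$. So $\|T\|\le3$ with probability tending to $1$ as $N\to\infty$; see \cite{Ve} for this and for the two facts used next.

For a fixed unit vector $y$, the function $Ty$ has the same law as $\mathbf f$. By Proposition \ref{majorant}(2), $\Phi(\mathbf f)$ is an $n^{11}N^{-1/2}$-Lipschitz function of $(\gamma_1,\dots,\gamma_N)$. The Gaussian concentration inequality gives
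$$\Prob\Big(\Phi(Ty)>\E\,\Phi(\mathbf f)+\frac1n\Big)\le\exp\Big(-\frac{cN}{n^{24}}\Big)$$
with an absolute constant $c>0$. The unit sphere of $\R^q$ has a $\frac13n^{-12}$-net with at most $(9n^{12})^q$ points. The probability that the event above occurs at some point of the net is at most
$$\exp\Big(\frac{N}{n^{24}}\Big(\frac{\log(9n^{12})}{n}-c\Big)\Big).$$
If $n_0$ is large, this tends to $0$ as $N\to\infty$.

Thus for large $L$ there is an injective $T$ with $\|T\|\le3$ and $\Phi(Ty)\le\E\,\Phi(\mathbf f)+\frac1n$ on the net. By Proposition \ref{majorant}(2), $\Phi(Ty)\le\E\,\Phi(\mathbf f)+\frac2n$ for every unit vector $y$. Scaling a function does not change its zero set, so parts (1) and (3) of the proposition show that the image of $T$ is the required subspace. \qed

\section{Sweepouts from polytopes}\label{sec:polytopes}

\begin{proposition}\label{polytope}
Let $(\theta_i,m_i)$ be a Crofton system of weight $m$, and let
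$$K=\{\xi\in\R^n:\ |\xi\cdot\theta_i|\le1\text{ for all }i\}.$$
Then $a_n\le2m\,|K|^{-1/n}$.
\end{proposition}

\begin{proof}
By (\ref{system}) the vectors $\theta_i$ span $\R^n$. So $K$ is bounded and its volume depends continuously on them, and we may assume that the system is rational. By Lemma \ref{crofton}, every non-zero $f\in V(K,L)$ has $\Area(Z_f)\le mL^n/\pi$. By Lemma \ref{linear} and (\ref{dim}) we get $\omega_p(\T_L)\le mL^n/\pi$ for some $p\sim|K|(L/2\pi)^n$. Rescale to unit volume and apply (\ref{weyl}).
\end{proof}

As the system approaches the uniform measure, $m\to1/c_n$ and $K\to B$, and we recover the bound $\beta_n$. We will see that for $n\geq3$ the weight can converge faster than the volume.

\subsection{All dimensions}
We use the theorem of Bourgain and Lindenstrauss on approximating the ball by sums of segments.

\begin{theorem}[\cite{BL}]\label{BL}
Fix $n\geq3$. For every small $\eps>0$ there are unit vectors $\theta_1,\dots,\theta_J$ and numbers $m_i>0$ such that
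$$1\le\sum_im_i\,|\theta_i\cdot\nu|\le1+\eps\qquad\text{for all }\nu\in S^{n-1},$$
with $J\le C(n)\,\eps^{-\frac{2(n-1)}{n+2}}\log(1/\eps)$.
\end{theorem}

\begin{lemma}\label{gain}
For $n\geq3$ there is a Crofton system with $2m|K|^{-1/n}<\beta_n$.
\end{lemma}

\begin{proof}
Take the system from Theorem \ref{BL}. Averaging over $\nu$ gives $m\le(1+\eps)/c_n$.

Put $\delta=c(n)J^{-1/(n-1)}$, with $c(n)$ so small that the caps of angular radius $\delta$ around the points $\pm\theta_i$ cover at most half of $S^{n-1}$. The radial function of $K$ is at least $1$ everywhere, and at least $1/\cos\delta$ outside these caps. Hence $|K|\geq v_n(1+\delta^2/4)$, and
$$2m|K|^{-1/n}\le\beta_n\,(1+\eps)\,(1+\delta^2/4)^{-1/n}.$$
By the bound on $J$ we have $\delta^2\geq\eps^{\frac4{n+2}+o(1)}$ as $\eps\to0$. Since $\frac4{n+2}<1$, this gives $\delta^2/\eps\to\infty$. So the right side is less than $\beta_n$ for small $\eps$.
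\end{proof}

For $n=2$ the exponent $\frac4{n+2}$ equals $1$ and the argument gives nothing, as it must by \cite{CM}.

\subsection{Dimension three}
Let $\varphi=(1+\sqrt5)/2$, and let $\theta_1,\dots,\theta_{10}$ be the vectors
$$(1,\pm1,\pm1),\quad(0,\varphi^{-1},\pm\varphi),\quad(\varphi^{-1},\pm\varphi,0),\quad(\varphi,0,\pm\varphi^{-1}),$$
divided by $\sqrt3$. They lie on the ten axes through the vertices of a regular dodecahedron. So $K$ is a regular icosahedron of inradius $1$, and $|K|=10\sqrt3\,(7-3\sqrt5)$.

The function $\sum|\theta_i\cdot\nu|$ is the support function of the zonotope $\sum[-\theta_i,\theta_i]$. Its minimum on $S^2$ is attained at the normal of a facet, and such a normal is orthogonal to two of the $\theta_i$. Up to symmetry there are two pairs of axes, one spanned by an edge of the dodecahedron and one by a diagonal of a face. They give the normals $(1,0,0)$ and $(0,1,-1)/\sqrt2$, where the function equals
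$$\frac{4+2\sqrt5}{\sqrt3}=4.891\ldots\qquad\text{and}\qquad\frac{5+3\sqrt5}{\sqrt6}=4.779\ldots$$
We obtain a Crofton system by taking all $m_i$ equal to $\sqrt6/(5+3\sqrt5)$. Proposition \ref{polytope} gives
\begin{equation}\label{ico}
a_3\le\frac{20\sqrt6}{5+3\sqrt5}\,\Big(10\sqrt3\,(7-3\sqrt5)\Big)^{-1/3}=2.438\ldots
\end{equation}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main}}
Apply Theorem \ref{buser} to a flat torus of unit volume. By (\ref{weyl}) and (\ref{classical}) we get $a_n\geq2v_n^{-1/n}$.

For $n\geq n_0$, Theorem \ref{rice}, Lemma \ref{linear} and (\ref{dim}) give
$$\omega_p(\T_L)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L^n\qquad\text{for some }p\sim n^{-25}v_n(L/2\pi)^n.$$
Rescale to unit volume and let $L\to\infty$. By (\ref{weyl}),
$$a_nv_n^{1/n}\le2\pi\,n^{25/n}\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)\le\sqrt{2\pi}+C'\,\frac{\log n}{n}.$$
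The finitely many $n<n_0$ are covered by (\ref{beta}) after enlarging the constant. The last statement follows from $v_n^{-1/n}\sim\sqrt{n/(2\pi e)}$. \qed

\subsection{Proof of Theorem \ref{strict}}
The inequality $a_n<\beta_n$ follows from Proposition \ref{polytope} and Lemma \ref{gain}. The upper bound for $a_3$ is (\ref{ico}). The lower bound is $a_3\geq2(4\pi/3)^{-1/3}=1.2407\ldots$, from Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{nodal}}
We show that
\begin{equation}\label{claim}
\liminf_{p\to\infty}\frac{\overline\omega_p(M)}{\sqrt{\lambda_p}\,\Vol(M)}\geq\frac1{\pi c_n}.
\end{equation}
By (\ref{weyl}), (\ref{classical}) and (\ref{beta}), this gives $\liminf\overline\omega_p/\omega_p\geq\beta_n/a_n$. The remaining statements then follow from Theorems \ref{strict} and \ref{main} and from (\ref{cn}).

Fix a small $\eps>0$. Using Riemann sums, choose pairwise non-parallel non-zero vectors $\xi_1,\dots,\xi_J\in\mathbb Q^n$ with
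$$\sum_i|\xi_i\cdot\nu|\le|\nu|\quad\text{for all }\nu,\qquad\sum_i|\xi_i|\geq\frac{1-\eps}{c_n}.$$
The function $w(x)=\prod_i\sin(\xi_i\cdot x)$ is periodic, and its frequencies $\sum\pm\xi_i$ have length at most $1$. The boundary of $\{w>0\}$ consists of $J$ families of parallel hyperplanes, with total area $\sum|\xi_i|/\pi$ per unit volume. By the definition of perimeter, there is a smooth periodic vector field $X$ with $|X|\le1$ such that the mean value of $1_{\{w>0\}}\dv X$ is at least $(1-2\eps)/(\pi c_n)$.

Choose finitely many disjoint coordinate balls in $M$ whose coordinate maps are $(1+\eps)$-bilipschitz, and a smooth function $0\le\psi\le1$ compactly supported in their union, with $\int\psi\,dx\geq(1-\eps)\Vol(M)$. Here $dx$ is the Euclidean measure in the coordinates. Put
$$\mu=(1+\eps)^{-2}\sqrt{\lambda_p},\qquad w_\mu(x)=\psi(x)\,w(\mu x).$$
The function $w_\mu$ is a fixed finite linear combination of terms $\psi e^{i\mu\xi\cdot x}$ with $|\xi|_g\le1+\eps$. So for each fixed $j$, as $p\to\infty$,
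$$\|\Delta^jw_\mu\|_{L^2}\le(C+o(1))\big((1+\eps)\mu\big)^{2j},$$
with $C$ independent of $j$. Let $f_p$ be the orthogonal projection of $w_\mu$ to the span of $\phi_0,\dots,\phi_p$. Then
$$\|w_\mu-f_p\|_{L^2}\le\lambda_p^{-j}\|\Delta^jw_\mu\|_{L^2}\le(C+o(1))(1+\eps)^{-2j}.$$
Since $j$ is arbitrary, $\|w_\mu-f_p\|_{L^2}\to0$.

The function $w$ is periodic and non-zero almost everywhere. It follows that inside $\{\psi>0\}$ the sets $\{f_p>0\}$ and $\{w(\mu x)>0\}$ differ by a set of measure $o(1)$. Testing the Euclidean perimeter of $\{f_p>0\}$ in the coordinate balls with the field $\psi(x)X(\mu x)$, we obtain
\begin{align*}
(1+\eps)^{n-1}\M(\partial\{f_p>0\})&\geq\int_{\{f_p>0\}}\dv\big(\psi(x)X(\mu x)\big)\,dx\\
&=\mu\int_{\{w(\mu x)>0\}}\psi(x)\,(\dv X)(\mu x)\,dx+o(\mu)\\
&\geq\mu\,\frac{(1-2\eps)(1-\eps)}{\pi c_n}\Vol(M)+o(\mu).
\end{align*}
Letting $p\to\infty$ and then $\eps\to0$ proves (\ref{claim}). \qed

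\end{document}
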